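\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}[1]{\mathcal{H}^{#1}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ti}{\tilde{\mathbf{i}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}_\delta}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Furstenberg sets at the critical exponent}
\author{Claude}
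\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E\subset\R^2$ have positive $\HH{\alpha}$ measure on every line of a family of positive $\HH{\beta}$ measure. Ren and Wang proved the sharp bound $\dim E\ge\gamma=\min\{\alpha+\beta,\frac{3\alpha+\beta}{2},\alpha+1\}$. We show that $\HH{h}(E)>0$ for $h(r)=r^{\gamma}\exp(C\log^{21/22}(1/r))$, and we prove the corresponding statement for Furstenberg classes defined by dimension functions. Both results come from a discretized estimate in which the usual loss $\delta^{\eta}$ is replaced by $\exp(-C\log^{21/22}(1/\delta))$. The argument does not use the theorem of Ren and Wang, Bourgain's projection theorem or any sum-product estimate. It therefore also gives a short new proof of the Furstenberg set conjecture in the plane.
\end{abstract}

\maketitle

\section{Introduction}

A Furstenberg set is a planar set that has a large intersection with many lines. We ask how small such a set can be when its size is measured more finely than by the Hausdorff dimension $\dim E$. The space of lines carries its usual metric, in which slope and intercept are locally bi-Lipschitz coordinates.

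\begin{definition}\label{def:F}
Let $0<\alpha\le1$ and $0<\beta\le2$. A set $E\subset\R^2$ belongs to the class $F^+_{\alpha\beta}$ if there is a family $\cL$ of lines with $\HH{\beta}(\cL)>0$ such that $\HH{\alpha}(E\cap\ell)>0$ for every $\ell\in\cL$.
\end{definition}

This class comes from Molter and Rela \cite{MR12}. They required the set of directions of $\cL$ to have positive $\HH{\beta}$ measure, so their sets satisfy Definition \ref{def:F}. Extending the classical bounds for the whole circle of directions \cite{Wol}, they proved
\[
\dim E\ge\max\{\alpha+\tfrac{\beta}{2},\ 2\alpha+\beta-1\}.
\]
They also showed that both bounds hold with a logarithmic gap: $\HH{h}(E)>0$ when $h$ is the corresponding power of $r$ times a suitable power of $\log(1/r)$.

These exponents are not optimal in general. Building on Orponen and Shmerkin \cite{OS23}, Ren and Wang \cite{RW} proved that the sharp bound is
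\begin{equation}\label{eq:gamma}
\dim E\ge\gamma(\alpha,\beta):=\min\Big\{\alpha+\beta,\ \frac{3\alpha+\beta}{2},\ \alpha+1\Big\}.
\end{equation}
The difficult range is $\alpha<\beta<2-\alpha$. There the proof goes through a chain of bootstrapping arguments that starts from Bourgain's projection theorem \cite{Bou}. Its discretized form loses a factor $\delta^\eta$, where $\eta>0$ is arbitrary and $\delta$ is small in terms of $\eta$. The later variants in \cite{OS26a,OS26b,CSWZ} have a loss of the same kind. As far as we know, no rate has been obtained in this range, and so no explicit dimension function of exponent $\gamma$ was known to give positive measure to these sets.

Our aim is to provide one. The simplest form of the result is the following.

\begin{proposition}\label{pro:main}
There is a constant $C=C(\alpha)$ such that $\HH{h}(E)>0$ for every $E\in F^+_{\alpha\beta}$, where, for small $r$,
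\[
h(r)=r^{\gamma(\alpha,\beta)}\exp\big(C\log^{21/22}(1/r)\big).
\]
\end{proposition}

It rests on an estimate at a single scale. Logarithms are in base $2$, and $\NN(E)$ is the number of dyadic cubes of side $\delta$ that meet $E$.

\begin{theorem}\label{thm:discrete}
There is an absolute constant $C$ with the following property. Let $0<s\le1$, $t\ge0$, $K\ge1$ and $\delta=2^{-n}$ with $n\ge1$. Let $(a,b,x)$ be a random point of $[0,1)^3$ that takes finitely many values. Assume that
\begin{equation}\label{eq:frostman}
\PP\big((a,b)\in Q\big)\le K2^{-tk},\qquad \PP(x\in I\mid a,b)\le K2^{-sk}
\end{equation}
for all dyadic squares $Q$ and dyadic intervals $I$ of side $2^{-k}$, $0\le k\le n$. If $(x,ax+b)\in E$ almost surely, then
\[
\log\NN(E)\ge\gamma(s,t)\,n-\frac{C}{s}\Big(n^{21/22}+\sqrt{n\log K}\Big).
\]
\end{theorem}

For bounded $K$ the loss is $\exp(-O(\log^{21/22}(1/\delta)))$. For $K\le\delta^{-cs^2\eta^2}$, with $c>0$ a small absolute constant, and for small $\delta$, we recover the bound $\NN(E)\ge\delta^{-\gamma+\eta}$ of Ren and Wang.

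\subsection{Dimension functions}

Let $\mathbb{H}$ be the class of non-decreasing, right continuous functions on $[0,\infty)$ that vanish exactly at $0$. For $h\in\mathbb{H}$, let $\HH{h}$ be the associated Hausdorff outer measure. Given $\h,\g\in\mathbb{H}$, the class $F_{\h\g}$ is defined as in Definition \ref{def:F}, with $\HH{\h}$ and $\HH{\g}$ in place of $\HH{\alpha}$ and $\HH{\beta}$. No measurability is assumed.

\begin{definition}
A function $\h\in\mathbb{H}$ is \emph{regular} if there is a constant $C$ such that
\[
\h(2^{-k})\le2^{Cn^{10/11}}\,\h(2^{-n})^{k/n}\qquad\text{for all } n\ge1\text{ and }0\le k\le n.
\]
\end{definition}

Functions equal to $r^\alpha\log^\theta(1/r)$ near $0$, with $\alpha>0$ and $\theta\in\R$, are regular. So is every $\h$ for which $-\log\h(2^{-k})$ is concave in $k$. For the class $F_{\h\g}$, Molter and Rela obtained lower bounds in terms of $\h\sqrt{\g}$ and $\h^2\g/r$. The next theorem gives the function that corresponds to \eqref{eq:gamma}.

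\begin{theorem}\label{thm:gauge}
Let $\h,\g\in\mathbb{H}$ be regular, with $\h(r)\le r^\alpha$ for some $\alpha>0$ and all small $r$. There is a constant $C=C(\h,\g)$ such that, if $h\in\mathbb{H}$ and
\[
h(r)\ge\h(r)\max\big\{\g(r),\sqrt{\h(r)\g(r)},\,r\big\}\exp\big(C\log^{21/22}(1/r)\big)
\]
for all small $r$, then $\HH{h}(E)>0$ for every $E\in F_{\h\g}$.
\end{theorem}

Here is the idea behind Theorem \ref{thm:discrete}. Observe $x$ at scale $2^{-u}$, the slope $a$ at scale $2^{-v}$, and the height of the line near $x$ at scale $2^{-u-v}$. The next $M$ binary digits of $x$ carry at most $M$ bits. For all but a few $v$, they are therefore almost independent of the next digits of the line. The same is true with the point and the line exchanged. When both statements hold, the local distribution of the height is almost invariant under the translations by $(a-a')(x-x')$. It is then spread out at every level that is the sum of a level where $x$ branches and a level where $a$ branches, and an elementary lemma counts these sums. This works on blocks of levels whose length is a small power of $n$. Longer blocks are few, and we treat them by Fourier analysis.

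Several ingredients have close precedents. The division of the scales into a Fourier part and a regular part follows \cite{RW}, and Lemma \ref{lem:highlow} is a form of the high--low method of \cite{GSW}. Local product structure drives the regular case in \cite{OS23,OS26b}, and the anisotropic cells are those of \cite{CPZ}. The use of local entropy and almost invariant measures goes back to \cite{HS,Hoc}, and appears in a related projection problem in \cite{Wu}. Branching scales of two sets are compared in \cite{Orp}, and pointwise information is applied to Furstenberg sets in \cite{LS}. Lemma \ref{lem:sumset} is an easy relative of Mann's theorem \cite{Man}. The four-point argument in Lemma \ref{lem:rigid} resembles the one in \cite{DJ}, and the last step of that lemma is in the spirit of \cite{DL}.

Section \ref{sec:prelim} fixes the notation. Long blocks are treated in Section \ref{sec:fourier} and short blocks in Section \ref{sec:comb}. In Section \ref{sec:proofs} we prove the results above and derive a sum-product estimate. Section \ref{sec:gap} discusses what remains open.

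\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ or $A=O(B)$ for a bound with an absolute constant, and $e(z)=e^{2\pi iz}$. We fix a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-4,4]$ and $\widehat\chi$ supported in $[-1,1]$. For a real number or vector $z$, we put $z_k=2^{-k}\lfloor2^kz\rfloor$, taken coordinatewise. Thus $z_k$ names the dyadic cube of side $2^{-k}$ that contains $z$.

Until Theorem \ref{thm:discrete} is proved, $(a,b,x)$ is as in that theorem, and
\[
y=ax+b,\qquad p=(x,y),\qquad \ell=(a,b).
\]
The parameters of the proof are
\[
\e=n^{-1/22}+2\sqrt{\frac{\log K}{n}},\quad \sigma=s-2\e,\quad R=\lfloor n^{1/21}\rfloor,\quad T=R^2,\quad U=\lceil\e n\rceil.
\]
Since $\gamma\le2$, the theorem is trivial if $n$ is bounded or if $\e>s/3$. So we assume that $n$ is large and $\e\le s/3$, and we will prove that $\log\NN(E)\ge\gamma n-O(\e n)$. Note that
\begin{equation}\label{eq:param}
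0<\sigma<1,\qquad \log n=o(\e R),\qquad R^{20}\le U<n,\qquad \log K\le\e U/4.
\end{equation}

For a discrete random variable $X$ and any random variable $Y$, the \emph{information} is $\ii(X\mid Y)=-\log\PP(X\mid Y)$. Here $\PP(X\mid Y)$ is the conditional probability of the value that $X$ actually takes, so $\ii(X\mid Y)$ is a non-negative random variable. Its mean is the entropy $H(X\mid Y)$.

An event is \emph{negligible} if its probability is $O(n^{-20})$. We write $A\lessapprox B$ if $A\le B+O(\log n)$ outside a negligible event. The negligible events below are indexed by a few integers of size $O(n)$, and there are $O(n^{10})$ of them in all. We may therefore discard them all at once. We say that $X$ is \emph{almost determined} by $Y$ if, given $Y$, it has only $n^{O(1)}$ possible values.

\begin{lemma}\label{lem:info}
Let $X,X'$ be discrete random variables.
\begin{enumerate}
\item[(a)] $\ii(X,X'\mid Y)=\ii(X\mid Y)+\ii(X'\mid X,Y)$.
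\item[(b)] $\ii(X\mid Y,Y')\lessapprox\ii(X\mid Y)$.
\item[(c)] If $F(Y)$ is a finite set determined by $Y$, then $\ii(X\mid Y)\lessapprox\log\#F(Y)$ on the event $X\in F(Y)$.
\item[(d)] If $Y$ is discrete and almost determined by $Y'$, and $X'$ is almost determined by $(X,Y)$, then $\ii(X'\mid Y')\lessapprox\ii(X\mid Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the product rule. The ratio $\PP(X\mid Y)/\PP(X\mid Y,Y')$ has mean at most $1$, so Markov's inequality gives (b). The values in $F(Y)$ of conditional probability less than $n^{-20}/\#F(Y)$ have total probability at most $n^{-20}$, which gives (c). Finally,
\begin{align*}
\ii(X'\mid Y')&\le\ii(Y\mid Y')+\ii(X'\mid Y,Y')\lessapprox\ii(X'\mid Y)\\
&\le\ii(X\mid Y)+\ii(X'\mid X,Y)\lessapprox\ii(X\mid Y).\qedhere
\end{align*}
\end{proof}

We measure the branching of the points on a line, and of the lines through a point, by the random functions
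\[
\phi(k)=\ii(x_k\mid\ell),\qquad \psi(k)=\ii(a_k\mid p_n).
\]
Both are non-decreasing and vanish at $0$. By \eqref{eq:frostman}, $\phi(k)\ge sk-\log K$ for $k\le n$. By Lemma \ref{lem:info}(c), $\phi(k)\lessapprox k$ and $\phi(k+1)-\phi(k)\lessapprox1$.

\begin{definition}
An integer $u\ge0$ is \emph{good} if $\phi(u+w)-\phi(u)\ge(\sigma+\e)w$ for all $0\le w\le n-u$. An integer $v\ge0$ is \emph{active} if $\psi(v+R)-\psi(v)\ge\e R$. Both properties depend on the outcome.
\end{definition}

For integers $u,v\ge0$, we suppress the dependence on $u$ and put
\[
\zeta=ax_u+b,\qquad L_v=(x_u,a_v,\zeta_{u+v}),\qquad G(v)=\ii(L_v)-\psi(v).
\]
The cell $L_v$ is rescaled by setting
\[
\tilde x=2^u(x-x_u),\qquad \tilde a=2^v(a-a_v),\qquad \tilde b=2^{u+v}(\zeta-\zeta_{u+v}).
\]
These numbers lie in $[0,1)$, and
\begin{equation}\label{eq:ytilde}
\tilde y:=\tilde a\tilde x+\tilde b=2^{u+v}\big(y-a_v(x-x_u)-\zeta_{u+v}\big).
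\end{equation}
Let $\tilde p=(\tilde x,\tilde y)$ and $\tilde\ell=(\tilde a,\tilde b)$. Then $L_{v+l}$ and $(L_v,\tilde\ell_l)$ determine each other. We write $\ti$ for information conditioned also on $L_v$, and we put
\begin{gather*}
\tilde\phi(w)=\phi(u+w)-\phi(u),\qquad \tilde\psi(w)=\psi(v+w)-\psi(v),\\
J(w)=\ti(\tilde p_w)-\ti(\tilde p_w\mid\tilde\ell_w)=\ti(\tilde\ell_w)-\ti(\tilde\ell_w\mid\tilde p_w).
\end{gather*}
From now on $u,v,w,l$ are non-negative integers. Whenever a block $[v,v+l]$ is considered, we assume that $u+v+l\le n$.

\begin{lemma}\label{lem:basic}
For $w\le l$ we have
\begin{gather}
G(v)+\psi(v)\gtrapprox tv-\log K,\label{eq:lines}\\
\ii(p_n)\gtrapprox G(v)+sn-u-\log K,\label{eq:points}\\
\min\{\ti(\tilde a_w),\ \ti(\tilde a_w\mid\tilde p_l),\ \ti(\tilde\ell_w\mid\tilde p_w)\}\gtrapprox\tilde\psi(w),\label{eq:psi}\\
\min\{\ti(\tilde x_w),\ \ti(\tilde p_w\mid\tilde\ell_w)\}\gtrapprox\tilde\phi(w),\qquad
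\ti(\tilde p_l\mid\tilde p_w,\tilde\ell_l)\gtrapprox\tilde\phi(l)-\tilde\phi(w),\label{eq:phi}\\
G(v+l)-G(v)\gtrapprox\max\{0,\ J(l),\ \ti(\tilde b_l\mid\tilde a_l)\}.\label{eq:gain}
\end{gather}
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:info} throughout. Since $b=\zeta-ax_u$, the square $\ell_v$ is almost determined by $L_v$. With \eqref{eq:frostman} this gives \eqref{eq:lines}.

By $\zeta=y-a(x-x_u)$ and \eqref{eq:ytilde}, the pair $(L_v,\tilde p_l)$ is almost determined by $(p_n,a_v)$. Since $\tilde\psi(w)=\ii(a_{v+w}\mid p_n,a_v)$, we get \eqref{eq:psi}.

The pair $(L_v,\tilde\ell_l)$ is a function of $(\ell,x_u)$, and $\tilde p_w$ is almost determined by $(\ell,x_{u+w})$. Since $\tilde\phi(l)-\tilde\phi(w)=\ii(x_{u+l}\mid\ell,x_{u+w})$, we get \eqref{eq:phi}.

For the same reasons, $\ii(L_v\mid p_n)\lessapprox\psi(v)$ and $\ii(p_n\mid L_v)\gtrapprox\phi(n)-\phi(u)$. Inserting these in the identity $\ii(p_n)=\ii(L_v)-\ii(L_v\mid p_n)+\ii(p_n\mid L_v)$ gives \eqref{eq:points}.

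Finally, $G(v+l)-G(v)=\ti(\tilde\ell_l)-\tilde\psi(l)$, so \eqref{eq:gain} follows from \eqref{eq:psi}.
\end{proof}

We will also need a simple covering lemma.

\begin{lemma}\label{lem:cover}
Let $k\le k'$ be integers, and let $F\subset\R$ have diameter at most $2^{-k}$. Let $N$ be the number of integers $j\in[k,k')$ such that two points of $F$ are at a distance in $(2^{-j-1},2^{-j}]$. Then $F$ is covered by $2^N$ closed intervals of length $2^{-k'}$.
\end{lemma}

\begin{proof}
A subset of $F$ of diameter at most $2^{-j}$ splits into two subsets of diameter at most $2^{-j-1}$. If $j$ is not counted by $N$, its diameter is already at most $2^{-j-1}$.
\end{proof}

\section{The Fourier type bound}\label{sec:fourier}

In this section we bound the growth of $G$ on blocks where $\psi$ first increases quickly and may then stop increasing. For a measure $\mu$ on the plane, let $\|\mu\|_w^2=\sum_Q\mu(Q)^2$, where $Q$ runs over the dyadic squares of side $2^{-w}$.

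\begin{lemma}\label{lem:highlow}
Let $\mu$ and $\nu$ be finite measures on $[0,1)\times[0,2)$ and $[0,1)^2$. Then
\[
(\mu\times\nu)\big\{(x,y,a,b):|y-ax-b|\le4\cdot2^{-l}\big\}\lesssim2^{-l}\sum_{w=0}^l2^{3w/2}\|\mu\|_w\|\nu\|_w.
\]
\end{lemma}

\begin{proof}
Majorize the indicator function by $\chi(2^l(y-ax-b))$. The left side is then $\lesssim2^{-l}\int_{|\xi|\le2^l}|\Lambda(\xi)|\,d\xi$, where
\[
\Lambda(\xi)=\iint e(\xi(y-ax-b))\,d\mu\,d\nu.
\]
The range $|\xi|\le1$ gives the term $w=0$. Now let $2^{w-1}<|\xi|\le2^w$. Write $x=x_w+2^{-w}x'$, and similarly for $y,a,b$. Then
\[
y-ax-b=y_w-a_wx_w-b_w+2^{-w}\Pi,\qquad \Pi=y'-b'-a_wx'-a'x_w-2^{-w}a'x'.
\]
Expand $e(\xi2^{-w}\Pi)$ in its power series. Each power $\Pi^m$ is a sum of $5^m$ products of a function of $(x,y)$ and a function of $(a,b)$, both bounded by $1$. At the cost of a factor $e^{10\pi}$, it is thus enough to bound the integral of
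\[
\Big|\sum_{0\le i,j<2^w}e(-\xi ij4^{-w})F_i(\xi)F'_j(\xi)\Big|.
\]
Here $F_i(\xi)=\sum_mc_{im}e(\xi m2^{-w})$, where $|c_{im}|$ is at most the $\mu$ measure of the dyadic square with corner $2^{-w}(i,m)$. The functions $F'_j$ are defined in the same way from $\nu$.

The large sieve inequality \cite{Mon} states that $\sum_i|\sum_{0\le j<N}z_je(j\theta_i)|^2\le(N+\eta^{-1})\sum_j|z_j|^2$ if the $\theta_i$ are $\eta$-separated modulo $1$. The numbers $\xi i4^{-w}$ are $2^{-w-1}$-separated modulo $1$, so the matrix $(e(-\xi ij4^{-w}))$ has norm $\lesssim2^{w/2}$. By Parseval's identity,
\[
\sum_i\int_{|\xi|\le2^w}|F_i|^2\,d\xi\le2^{w+1}\|\mu\|_w^2,
\]
and likewise for the $F'_j$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:saturation}
Let $q\in\{0,\dots,n\}$ and $\theta(w)=\min\{(1-\sigma)w,q\}$. Outside a negligible event, if
\[
\tilde\psi(w)\ge\theta(w)\quad\text{and}\quad\tilde\phi(w)\ge(1+\e)w-\theta(w)\qquad\text{for all }w\le l,
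\]
then $J(l)\ge l-3R$.
\end{lemma}

\begin{proof}
Fix integers $0\le l'\le l$ and $0\le D\le2n$, and let $D'=\max\{2R,D-\e R/2\}$. We first show that $J(l')\gtrapprox l'-D'$ on the event where
\begin{equation}\label{eq:marginals}
\ti(\tilde p_w)\ge(2+\e)w-\theta(w)-D,\qquad \ti(\tilde\ell_w)\ge w+\theta(w)-D\qquad(w\le l').
\end{equation}

Condition on $L_v$. Let $\mu$ be the law of $\tilde p$ restricted to the points that satisfy the first family of inequalities in \eqref{eq:marginals}. Let $\nu$ be the law of $\tilde\ell$ restricted to the lines that satisfy the second. Both restrictions are to unions of squares of side $2^{-l'}$. The total masses are at most $1$, so
\[
2^{3w/2}\|\mu\|_w\|\nu\|_w\le\min\{2^{3w/2},2^{D-\e w/2}\}\le2^{D'}\qquad(w\le l').
\]
If $(P,Q)$ is a possible value of $(\tilde p_{l'},\tilde\ell_{l'})$, then $|y-ax-b|\le4\cdot2^{-l'}$ throughout $P\times Q$. Moreover, its probability is $2^{J(l')}\PP(P)\PP(Q)$. By Lemma \ref{lem:highlow}, the probability that \eqref{eq:marginals} holds and $J(l')\le j$ is $\lesssim n2^{j-l'+D'}$. This is negligible for $j=l'-D'-30\log n$, as claimed.

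Now discard these events for all $l'$ and $D$. Let $D_0=\max_{w\le l}(w-J(w))$, attained at $w=l'$. Then $0\le D_0\lessapprox n$. By \eqref{eq:psi} and \eqref{eq:phi},
\[
\ti(\tilde p_w)\gtrapprox J(w)+\tilde\phi(w),\qquad \ti(\tilde\ell_w)\gtrapprox J(w)+\tilde\psi(w).
\]
Hence \eqref{eq:marginals} holds with an integer $D=D_0+O(\log n)$, and so
\[
D_0\le\max\{2R,\ D_0-\e R/2\}+O(\log n).
\]
Since $\log n=o(\e R)$, this forces $D_0\le3R$.
\end{proof}

The next lemma uses only the fact that two transversal lines meet in a small set.

\begin{lemma}\label{lem:twolines}
Let $l\ge R$ and $w\le l$. On the event that $v$ is active,
\[
J(l)\gtrapprox J(w)+\tilde\phi(l)-\tilde\phi(w)-R.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\ti(\tilde p_l\mid\tilde p_w,\tilde\ell_l)$. Since $\ti(\tilde p_w\mid\tilde\ell_l)\lessapprox\ti(\tilde p_w\mid\tilde\ell_w)$, the chain rule gives
\[
J(l)\gtrapprox J(w)+\ti(\tilde p_l\mid\tilde p_w)-\Theta.
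\]
By \eqref{eq:phi}, it suffices to prove that $\ti(\tilde p_l\mid\tilde p_w)\gtrapprox2\Theta-R$. We may assume that $\Theta\le3n$ and, by \eqref{eq:psi}, that $\ti(\tilde a_R\mid\tilde p_l)\ge\e R/2$.

Condition on $(L_v,\tilde p_w)$ and fix an integer $0\le j\le3n$. Let $\Omega$ be the set of possible values $(P,Q)$ of $(\tilde p_l,\tilde\ell_l)$ such that
\[
\PP(P\mid Q)\le2^{-j},\qquad \PP(P)\ge n^{40}2^{R-2j},\qquad \PP(I_Q\mid P)\le2^{-\e R/2},
\]
where $I_Q$ is the value of $\tilde a_R$ on $Q$. By the Cauchy--Schwarz inequality,
\[
\PP(\Omega)^2\le\sum_{(P,Q),(P,Q')\in\Omega}\frac{\PP(P,Q)\,\PP(P,Q')}{\PP(P)}.
\]
The terms in which $I_Q$ and $I_{Q'}$ are equal or adjacent contribute at most $3\cdot2^{-\e R/2}$. In the other terms the slopes differ by at least $2^{-R}$, so each pair $Q,Q'$ occurs with $O(2^R)$ squares $P$. Each such term is at most $n^{-40}2^{-R}\PP(Q)\PP(Q')$. Hence $\Omega$ is negligible. Taking $j=\lfloor\Theta\rfloor$ gives the required inequality.
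\end{proof}

\begin{theorem}[Long blocks]\label{thm:long}
The following holds outside a negligible event. Suppose that $u$ is good, $v$ is active, $q\ge0$, and $\tilde\psi(w)\ge\min\{(1-\sigma)w,q\}$ for all $w\le l$. Then
\[
G(v+l)-G(v)\ge\min\{l,\ \sigma l+q\}-O(R).
\]
\end{theorem}

\begin{proof}
By \eqref{eq:gain}, we may assume that $l\ge R$, and it is enough to bound $J(l)$. We may also assume that $q\in\{0,\dots,n\}$. Define $\theta$ as in Lemma \ref{lem:saturation}. Let $w^*\le l$ be the largest integer such that $\tilde\phi(w)\ge(1+\e)w-\theta(w)$ for all $w\le w^*$. By that lemma, $J(w^*)\ge w^*-3R$, and we are done if $w^*=l$.

Otherwise the inequality for $\tilde\phi$ fails at $w^*+1$. Since $u$ is good, this can happen only if $\theta(w^*+1)=q$. Hence $\tilde\phi(w^*)\le w^*+1+\e l-q$. Lemma \ref{lem:twolines} now gives
\[
J(l)\ge w^*+(\sigma+\e)l-\tilde\phi(w^*)-O(R)\ge\sigma l+q-O(R).\qedhere
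\]
\end{proof}

\section{The combinatorial bound}\label{sec:comb}

We turn to blocks of length at most $T$, on which no assumption is made about the shape of $\psi$. Three lemmas are needed. For a set $S$ of non-negative integers, write $S[w]=\#(S\cap[0,w))$.

\begin{lemma}\label{lem:sumset}
Let $S_1,S_2$ be sets of non-negative integers, with $0\in S_2$ and $S_1[w]\ge\sigma w$ for all $w\le l$. If $S=S_1+S_2+\{0,1\}$, then
\[
S[l]\ge\min_{0\le w\le l}\{\sigma w+S_2[w]+l-w\}.
\]
\end{lemma}

\begin{proof}
We use induction on $l$. If $S$ contains all of $0,\dots,l-1$, take $w=0$. Otherwise let $j<l$ be the first non-negative integer missing from $S$. Since $\sigma>0$, we have $0\in S_1$, and so $j\ge2$. As $j-1\notin S_1+S_2$, the sets $S_1\cap[0,j)$ and $j-1-(S_2\cap[0,j))$ are disjoint. Therefore $S_1[j]+S_2[j]\le j$.

Let $k$ be the first element of $S_2\cap[j,l)$, or $k=l$ if there is none. Since $S\supset S_1$,
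\[
S[k]\ge j+S_1[k]-S_1[j]\ge S_2[j]+S_1[k]\ge S_2[k]+\sigma k.
\]
If $k=l$ we are done. If not, apply the inductive hypothesis to $S_1$, the non-negative part of $S_2-k$, and $l-k$, and add the two inequalities.
\end{proof}

The second lemma turns approximate translation invariance into a sumset of levels.

\begin{lemma}\label{lem:rigid}
Let $\mu_1,\mu_2$ be finitely supported probability measures on $[0,1)$. Let $g_X$ and $f_A$ be unit vectors in $L^2(\R)$, indexed by the supports of $\mu_1$ and $\mu_2$ respectively, and put
\begin{equation}\label{eq:kappa}
\kappa=\sum_{X,A}\mu_1(X)\mu_2(A)\int|f_A(z)-g_X(z+AX)|^2\,dz.
\end{equation}
For every $\rho>0$ there are sets $S_1,S_2\subset\{0,\dots,T-1\}$ and $F_i\subset\operatorname{supp}\mu_i$ with the following properties.
\begin{enumerate}
\item[(i)] We have $\mu_i(F_i)\ge1-2T\rho$. For each $w\le T$, the set $F_i$ meets at most $2^{S_i[w]+1}$ dyadic intervals of length $2^{-w}$.
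\item[(ii)] Let $S=S_1+S_2+\{0,1\}$. Let $B_A$ be the union of the dyadic intervals $I$ of length $2^{-l}$, $0\le l\le T$, with $\int_I|f_A|^2>C_02^{-S[l]}$, where $C_0$ is an absolute constant. Then
\[
\sum_A\mu_2(A)\int_{B_A}|f_A|^2\lesssim\kappa/\rho^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The sets of levels.} For $0\le w<T$, join two points of $\operatorname{supp}\mu_i$ by an edge if their distance lies in $(2^{-w-1},2^{-w}]$. Put non-negative weights on the edges so that the weights at each point $z$ add up to at most $\mu_i(z)$, and so that the total weight is as large as possible. Let $w\in S_i$ if this total is at least $\rho$.

By maximality, every edge has an endpoint $z$ at which the weights add up to exactly $\mu_i(z)$. If $w\notin S_i$, these points have total measure at most $2\rho$. Remove them for all $w\notin S_i$, and let $F_i$ be what remains. Then (i) follows from Lemma \ref{lem:cover}.

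\emph{The spectrum.} Norms of functions of $(X,A)$ are taken in $L^2(\mu_1\times\mu_2)$. For $\xi\in\R$, let
\[
\Delta(\xi)=\inf\|e(\xi AX)-\omega(X)\omega'(A)\|,
\]
where the infimum is over all functions $\omega,\omega'$ of modulus $1$. Then $\Delta$ is continuous, $\Delta\le2$, and $\Delta(\xi-\xi')\le\Delta(\xi)+\Delta(\xi')$. Put $\Xi=\{\xi:\Delta(\xi)\le\rho/200\}$.

Fix $\xi$, and write $\Phi(A)=\widehat{f_A}(\xi)$, $\Gamma(X)=\widehat{g_X}(\xi)$ and $\eta=\|\Phi-e(\xi AX)\Gamma\|$. We claim that
\begin{equation}\label{eq:six}
\|\Phi\|\,\Delta(\xi)\le6\eta.
\end{equation}
We have $\||\Phi|-|\Gamma|\|\le\eta$. Averaging over $X$ gives $\||\Phi|-c\|\le\eta$, where $c$ is the mean of $|\Gamma|$. Write $\Phi=|\Phi|\Phi_0$ and $\Gamma=|\Gamma|\Gamma_0$, with $|\Phi_0|=|\Gamma_0|=1$. Pointwise,
\[
|\Phi|\,|\Phi_0-e(\xi AX)\Gamma_0|\le2|\Phi-e(\xi AX)\Gamma|.
\]
Replacing the factor $|\Phi|$ by $c$ costs at most $2\eta$ in norm, so $c\Delta(\xi)\le4\eta$. Since $\|\Phi\|\le c+\eta$, \eqref{eq:six} follows. By Plancherel's theorem, $\int\eta^2\,d\xi=\kappa$. So if $f_A^*$ is defined by $\widehat{f_A^*}=1_\Xi\widehat{f_A}$, then
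\begin{equation}\label{eq:approx}
\sum_A\mu_2(A)\int|f_A-f_A^*|^2\lesssim\kappa/\rho^2.
\end{equation}

\emph{Gaps in the spectrum.} Let $w_1\in S_1$, $w_2\in S_2$, $w=w_1+w_2$ and $2^{w-4}\le|\xi|\le2^{w-1}$. Take an edge $\{X,X'\}$ at level $w_1$ and an edge $\{A,A'\}$ at level $w_2$. Then $|\xi(A-A')(X-X')|$ lies in $(2^{-6},1/2]$, and hence
\[
\big|e(\xi AX)\,\overline{e(\xi AX')}\,\overline{e(\xi A'X)}\,e(\xi A'X')-1\big|\ge1/16.
\]
The same alternating product, formed from $\omega(X)\omega'(A)$, equals $1$. So the errors $|e(\xi AX)-\omega(X)\omega'(A)|$ at the four corners add up to at least $1/16$.

Orient the edges arbitrarily, and take $L^2$ norms with respect to the product of the two systems of weights. Its total mass is at least $\rho^2$, and the distribution of each corner is dominated by $\mu_1\times\mu_2$. We obtain $\rho/16\le4\Delta(\xi)$. On the other hand, $\Delta\le\rho/100$ on $\Xi-\Xi$. Therefore $\xi\notin\Xi-\Xi$.

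It follows that, for each $j\in S$, no two points of $\Xi$ are at a distance in $(2^{j-4},2^{j-3}]$. By Lemma \ref{lem:cover}, the part of $\Xi$ in an interval of length $2^{l-4}$ is covered by $2^{l-S[l]}$ intervals of length $2^{-4}$. So $\Xi$ meets every interval of length $2^l$ in a set of measure at most $2^{l-S[l]}$.

\emph{Conclusion.} Let $I$ be an interval of length $2^{-l}$ with center $z_0$, and let $\chi_I(z)=\chi(2^l(z-z_0))$. Then $|\widehat{\chi_I}|\lesssim2^{-l}1_{[-2^l,2^l]}$. By Schur's test,
\[
\int_I|f_A^*|^2\le\iint_{\Xi\times\Xi}|\widehat{f_A}(\xi)|\,|\widehat{f_A}(\xi')|\,|\widehat{\chi_I}(\xi'-\xi)|\,d\xi\,d\xi'\le\frac{C_0}{4}2^{-S[l]}
\]
for an absolute constant $C_0$. If $I$ is one of the intervals that form $B_A$, it follows that $\int_I|f_A|^2\le4\int_I|f_A-f_A^*|^2$. Summing over the maximal such intervals and using \eqref{eq:approx} proves (ii).
\end{proof}

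The third lemma shows that \eqref{eq:kappa} is small in most cells. To avoid the boundaries of dyadic intervals, we observe the height of the line through a small noise. Let $\tau_i$, $i\in\Z$, be uniform on $[0,1]$, independent of each other and of $(a,b,x)$. Put
\[
d=\lceil2\log n\rceil,\qquad M=2T,\qquad N(j)=\sum_{i\ge j-d}2^{-i}\tau_i.
\]
For each pair $(u,v)$ define
\begin{gather*}
X=\tilde x_M,\qquad A=\tilde a_M,\qquad Z=2^{u+v}\big(\zeta+N(u+v+M)\big),\\
Y=2^{u+v}\big(\zeta+N(u+v)\big),\qquad \cC=\cC_{u,v}=(x_u,a_v,Y).
\end{gather*}
Conditionally on $\cC$, let $\mu_1$ and $\mu_2$ be the laws of $X$ and $A$, and let $f_A$ be the square root of the density of $Z$ given $A$.

\begin{lemma}\label{lem:indep}
There are unit vectors $g_X$, depending on $u$, $v$ and $\cC$, such that the mean value $\kappa(u,v)$ of \eqref{eq:kappa} satisfies
\[
\sum_{u<U}\sum_{v<n}\kappa(u,v)\lesssim T^2n.
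\]
\end{lemma}

\begin{proof}
Put $Z'=Z+\tilde a\tilde x$ and $\cC'=\cC'_{u,v}=(x_u,a_v,Y+\tilde a\tilde x)$. By \eqref{eq:ytilde}, the last entry of $\cC'$ equals $2^{u+v}(y-a_v(x-x_u)+N(u+v))$. Thus $\cC_{u,v+M}$ carries the same information as $(x_u,a_v,A,Z)$, and $\cC'_{u+M,v}$ carries the same information as $(x_u,a_v,X,Z')$.

The difference $Y-Z$ is independent of $(a,b,x,N(u+v+M))$. We can therefore write two conditional mutual informations as
\begin{align*}
\kappa_1(u,v)&:=I(X;A,Z\mid\cC)=H(x_{u+M}\mid\cC_{u,v})-H(x_{u+M}\mid\cC_{u,v+M}),\\
\kappa_2(u,v)&:=I(A;X,Z'\mid\cC')=H(a_{v+M}\mid\cC'_{u,v})-H(a_{v+M}\mid\cC'_{u+M,v}).
\end{align*}
All these entropies lie in $[0,M]$. Telescoping in each residue class modulo $M$ gives
\[
\sum_v\kappa_1(u,v)\le M^2,\qquad \sum_u\kappa_2(u,v)\le M^2.
\]
Since $U<n$ and $2^{-d}\le n^{-2}$, it remains to prove that $\kappa(u,v)\lesssim\kappa_1+\kappa_2+2^{-d}$.

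First we compare the laws of $(\cC,X,A,Z+AX)$ and $(\cC',X,A,Z')$. Condition on $(a,b,x)$. The first vector becomes the second if we shift the noise $2^{u+v}N(u+v+M)$ by $\tilde a\tilde x-AX$, and the independent noise $Y-Z$ by $AX$. These shifts have size at most $2^{1-M}$ and $1$. The two noises contain independent summands that are uniform on intervals of lengths $2^{d-M}$ and $2^d$, respectively. Hence the two laws are at total variation distance $O(2^{-d})$.

Let $P(c,X,A,z)$ and $P'(c,X,A,z)$ be the densities of $(\cC,X,A,Z)$ and $(\cC',X,A,Z')$, with respect to counting and Lebesgue measures. For probability densities $P$ and $Q$, the quantity $\|\sqrt P-\sqrt Q\|_2^2$ is at most the relative entropy of $P$ with respect to $Q$, and at most $\|P-Q\|_1$. Therefore
\begin{gather*}
\|\sqrt P-r\,f_A\|_2^2\le\kappa_1,\qquad \|\sqrt{P'}-r'g_X\|_2^2\le\kappa_2,\\
\big\|\sqrt{P(c,X,A,z)}-\sqrt{P'(c,X,A,z+AX)}\big\|_2^2\lesssim2^{-d}.
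\end{gather*}
Here $r^2$ is the density of $\cC$ at $c$ times $\mu_1(X)\mu_2(A)$, and $r'$ is the analogous function of $(c,X,A)$ for $\cC'$. The function $g_X$ is the square root of the density of $Z'$ given $X$ and $\cC'=c$. Where it is undefined, we take any unit vector. By the triangle inequality,
\[
\|r\,f_A(z)-r'g_X(z+AX)\|_2^2\lesssim\kappa_1+\kappa_2+2^{-d}.
\]
For unit vectors $f,g$ and numbers $r,r'\ge0$, we have $|r-r'|\le\|rf-r'g\|$, and so $r\|f-g\|\le2\|rf-r'g\|$. Applying this for each $(c,X,A)$ completes the proof.
\end{proof}

\begin{theorem}[Short blocks]\label{thm:short}
There are events $\cF_{u,v}$, for $u<U$ and $v<n$, with
\begin{equation}\label{eq:failures}
\sum_{u<U}\sum_{v<n}\PP(\cF_{u,v})\lesssim UnR^{-4},
\end{equation}
such that the following holds outside $\cF_{u,v}$ and a negligible event. If $u$ is good, $v$ is active and $l\le T$, then
\[
G(v+l)-G(v)\ge\min_{0\le w\le l}\{\sigma w+\tilde\psi(w)+l-w\}-O(R).
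\]
\end{theorem}

\begin{proof}
For each value of $\cC$, apply Lemma \ref{lem:rigid} with $\rho=R^{-6}$. There are finitely many choices for $S_i$ and $F_i$, so they can be chosen measurably. Let $\cF_{u,v}$ be the event that $X\notin F_1$, or $A\notin F_2$, or $Z\in B_A$. Its probability is $\lesssim T\rho+\kappa(u,v)/\rho^2$. By Lemma \ref{lem:indep}, the sum in \eqref{eq:failures} is $\lesssim UnR^{-4}+R^{16}n$. This is enough, since $U\ge R^{20}$.

Next we remove the noise. If $V$ is a function of $(a,b,x)$, then
\begin{equation}\label{eq:denoise}
\ii(V\mid\cC)\gtrapprox\ii(V\mid L_v,Y)\gtrapprox\ti(V).
\end{equation}
The first inequality is Lemma \ref{lem:info}(b). For the second, note that the density of $Y$ given $(V,L_v)$ is at most $2^{-d}$. Given $L_v$, the variable $Y$ lies in an interval of length $2^{d+2}$. So, outside a negligible event, its density given $L_v$ is at least $n^{-20}2^{-d}$ at the observed value. Bayes' formula then gives $\PP(V\mid L_v,Y)\le n^{20}\PP(V\mid L_v)$.

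Now assume that $\cF_{u,v}$ does not occur. Combining Lemma \ref{lem:rigid}(i), Lemma \ref{lem:info}(c), \eqref{eq:denoise}, \eqref{eq:psi} and \eqref{eq:phi}, we get for $w\le l$
\begin{equation}\label{eq:levels}
S_1[w]\gtrapprox\tilde\phi(w)\ge(\sigma+\e)w,\qquad S_2[w]\gtrapprox\tilde\psi(w).
\end{equation}
The pair $(L_v,\tilde a_l)$ is almost determined by $(\cC,A)$. Also, $Z_l$ is almost determined by $(L_v,\tilde b_l)$, because the noise in $Z$ is at most $2^{d+1-M}\le2^{-l}$. By \eqref{eq:gain}, Lemma \ref{lem:info}(d) and the fact that $Z\notin B_A$,
\begin{equation}\label{eq:GS}
G(v+l)-G(v)\gtrapprox\ti(\tilde b_l\mid\tilde a_l)\gtrapprox\ii(Z_l\mid\cC,A)\ge S[l]-\log C_0.
\end{equation}

If $l\le2R$, the theorem follows from \eqref{eq:gain} by taking $w=0$. So let $l>2R$. Let $i$ minimize $S_1[w]-\sigma w$ over $0\le w\le l$. The minimum is at most $0$, so \eqref{eq:levels} gives $\e i=O(\log n)$, and hence $i\le R$. Since $v$ is active, \eqref{eq:levels} also gives $S_2[R]>0$. Thus $j=\min S_2$ is less than $R$.

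Apply Lemma \ref{lem:sumset} to the non-negative part of $S_1-i$, the set $S_2-j$ and the length $l-i-j$. For some $w\le l-i-j$ we obtain
\[
S[l]\ge\sigma w+S_2[j+w]+l-i-j-w\ge\sigma w+\tilde\psi(w)+l-w-O(R).
\]
Together with \eqref{eq:GS}, this proves the theorem.
\end{proof}

\section{The bound at the critical exponent}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:discrete}]
By Lemma \ref{lem:info}(c), $\ii(p_n)\lessapprox\log\NN(E)$. By \eqref{eq:failures} and Markov's inequality, there is an outcome that avoids all our negligible events and belongs to only $O(UnR^{-4})$ of the events $\cF_{u,v}$. We fix this outcome. The rest of the proof is deterministic.

\emph{Choice of $u$.} Let $\Phi(k)=\phi(k)-(\sigma+\e)k$ and $\Phi^*(u)=\min_{u\le k\le n}\Phi(k)$. We have $\Phi(k)\ge\e k-\log K$. So $\Phi^*(0)\le0$ and, by \eqref{eq:param}, $\Phi^*(U)\ge\e U/2$. If $\Phi^*(u+1)>\Phi^*(u)$, then $\Phi^*(u)=\Phi(u)$. In that case $u$ is good, and the increase is at most $\Phi(u+1)-\Phi(u)\le O(\log n)$. Since $\log n=o(\e R)$, there are at least $U/R$ good integers $u<U$. We fix one of them for which $\cF_{u,v}$ occurs for only $O(nR^{-3})$ values of $v$.

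\emph{Choice of the blocks.} Put $m=n-U$ and
\[
\bar\psi(v)=\sum_{w<v,\ w\text{ active}}\big(\psi(w+1)-\psi(w)\big),\qquad \Psi(v)=\bar\psi(v)-(1-\sigma)v.
\]
The increments of $\bar\psi$ are at most those of $\psi$. The inactive integers below $v$ are covered by at most $v/R+1$ intervals $[w,w+R)$ with $w$ inactive. Hence
\begin{equation}\label{eq:psibar}
\psi(v)\le\bar\psi(v)+O(\e n)\qquad(v\le m).
\end{equation}

Let $v_0$ be the first active integer in $[0,m)$, or $v_0=m$ if there is none. Call $v\in[v_0,m)$ a \emph{breakpoint} if it is active and $\Psi(v)\le\Psi(w)$ for all $w\in[v_0,v]$. If $v_0<m$, then $v_0$ is a breakpoint. We will move from $v_0$ to $m$ by two kinds of steps. The aim in each step, from $v$ to $v'$, is the inequality
\begin{equation}\label{eq:step}
G(v')-G(v)\ge\sigma(v'-v)+\bar\psi(v')-\bar\psi(v)-O(R).
\end{equation}

\emph{Short steps.} Let $v\le v'\le v+T$ be breakpoints, and let $l=v'-v$. For $w\le l$,
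\[
\sigma w+\tilde\psi(w)+l-w\ge l+\Psi(v+w)-\Psi(v)\ge l+\Psi(v')-\Psi(v)=\sigma l+\bar\psi(v')-\bar\psi(v).
\]
So Theorem \ref{thm:short} gives \eqref{eq:step}, unless $\cF_{u,v}$ occurs. The last expression is at most $l\le T$, because $\Psi(v')\le\Psi(v)$. By \eqref{eq:gain}, it follows that \eqref{eq:step} always holds with an additional error $T$.

\emph{Long steps.} Let $v$ be a breakpoint, and let $v'$ be the next one, or $v'=m$ if there is none. Suppose first that there is a least $v^*\in(v,v']$ with $\Psi(v^*)\le\Psi(v)$. This is always so when $v'<m$. The function $\Psi$ decreases across inactive integers. So the first active integer in $[v^*,v')$, if there were one, would be a breakpoint. Hence $\bar\psi$ is constant on $[v^*,v']$. With $q=\bar\psi(v')-\bar\psi(v)$, we obtain
\[
q\le(1-\sigma)(v'-v),\qquad \tilde\psi(w)\ge\min\{(1-\sigma)w,q\}\quad\text{for }w\le v'-v.
\]
Theorem \ref{thm:long} then gives \eqref{eq:step}.

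If there is no such $v^*$, then $v'=m$ and $\tilde\psi(w)\ge(1-\sigma)w$ for all $w\le m-v$. Theorem \ref{thm:long} with $q=n$ gives
\begin{equation}\label{eq:last}
G(m)-G(v)\ge m-v-O(R).
\end{equation}

\emph{Summation.} Start at $v_0$. From a breakpoint $v$, take a short step to the last breakpoint in $[v,v+T]$, and then take a long step. This either reaches $m$ or advances by more than $T$. So there are at most $n/T+1$ rounds, and the total error is
\[
(n/T+1)\,O(R)+T\cdot O(nR^{-3})=O(n/R)=O(\e n).
\]
Let $v_1$ be the starting point of the last step if that step is of the form \eqref{eq:last}, and let $v_1=m$ otherwise. Since $\bar\psi(v_0)=0$, adding the steps and using \eqref{eq:psibar} gives
\begin{align*}
G(v_1)-\psi(v_1)&\ge G(v_0)+\sigma(v_1-v_0)-O(\e n),\\
G(m)&\ge G(v_1)+m-v_1-O(\e n).
\end{align*}
By \eqref{eq:lines} and \eqref{eq:psibar},
\[
G(v_0)\ge tv_0-O(\e n),\qquad G(v_1)+\psi(v_1)\ge tv_1-O(\e n).
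\]
Averaging the two inequalities that contain $\psi(v_1)$, we conclude that
\begin{align*}
G(m)&\ge tv_0+\frac{\sigma+t}{2}(v_1-v_0)+(m-v_1)-O(\e n)\\
&\ge\min\Big\{t,\frac{s+t}{2},1\Big\}\,n-O(\e n).
\end{align*}
Finally, \eqref{eq:points} with $v=m$ yields $\log\NN(E)\ge\gamma(s,t)n-O(\e n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauge}]
For $F\subset[0,1)^j$, let $\mathcal M^{\h}(F)$ be the infimum of $\sum\h(\operatorname{side}Q)$ over all covers of $F$ by dyadic subcubes $Q$ of $[0,1)^j$. This outer measure has the same null sets as $\HH{\h}$. We use Frostman's lemma in its finite form, which is the first step of the proof of \cite[Theorem 8.8]{Mat} and is valid for arbitrary sets. It says that if $\mathcal M^{\h}(F)\ge\eta>0$ and $n\ge1$, then some probability measure on a finite subset of $F$ gives mass at most $\h(2^{-k})/\eta$ to each dyadic cube of side $2^{-k}$, $0\le k\le n$.

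Let $E\in F_{\h\g}$. By countable subadditivity, we may pass to a subfamily of $\cL$ and apply a rigid motion so that the lines have the form $y=ax+b$ with $(a,b)\in[0,1)^2$. In the same way we may assume that, for some $0<c<1$,
\[
\mathcal M^{\g}(\cL)\ge c,\qquad \mathcal M^{\h}\{x\in[0,1):(x,ax+b)\in E\}\ge c\quad\text{for all }(a,b)\in\cL.
\]

Cover $E$ by dyadic squares of side at most $2^{-n_0}$, with $n_0$ large. Let $E_n$ be the union of those of side $2^{-n}$. Since $\sum_{n\ge n_0}n^{-2}<1$, each line has an $n\ge n_0$ with
\[
\mathcal M^{\h}\{x\in[0,1):(x,ax+b)\in E_n\}\ge cn^{-2}.
\]
For the same reason, one value of $n$ serves a family of lines whose $\mathcal M^{\g}$ measure is at least $cn^{-2}$. Choose $(a,b)$ according to a Frostman measure on this family, and then choose $x$ according to a Frostman measure on the corresponding set.

Define $s$ and $t$ by $2^{-sn}=\max\{\h(2^{-n}),2^{-n}\}$ and $2^{-tn}=\g(2^{-n})$. Then $\min\{\alpha,1\}\le s\le1$. Also $2^{-sn}\le\h(2^{-n})/c$, because $2^n\h(2^{-n})\ge\mathcal M^{\h}([0,1))\ge c$. By regularity, \eqref{eq:frostman} holds with $\log K\le C'n^{10/11}$, where $C'$ depends only on $\h$ and $\g$ once $n_0$ is large.

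By Theorem \ref{thm:discrete}, $E_n$ consists of at least $2^{\gamma(s,t)n-C''n^{21/22}}$ squares, with $C''=C''(\h,\g)$. Since
\[
2^{-\gamma(s,t)n}\le c^{-2}\,\h(r)\max\big\{\g(r),\sqrt{\h(r)\g(r)},\,r\big\}\qquad\text{at }r=2^{-n},
\]
these squares alone contribute at least $1$ to $\sum h(\operatorname{side}Q)$, provided that $C>C''$ and $n_0$ is large. Hence $\HH{h}(E)>0$.
\end{proof}

Proposition \ref{pro:main} is the case $\h(r)=r^\alpha$, $\g(r)=r^\beta$. Here $C'=1$ is admissible, so the constant depends only on $\alpha$. The bound \eqref{eq:gamma} follows at once. The argument of Elekes \cite{Ele} also turns Theorem \ref{thm:discrete} into an effective form of the sum-product estimate of \cite{RW}.

\begin{corollary}
Let $0<s\le1$ and $K\ge1$. Let $F\subset[1,2]$ be a non-empty finite set with $\#(F\cap I)\le K|I|^s\#F$ for all intervals $I$ of length at least $\delta$. Then, for small dyadic $\delta$ and some $C=C(s,K)$,
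\[
\NN(F+F)\,\NN(F\cdot F)\ge\delta^{-\min\{5s/2,\,1+s\}}\exp\big(-C\log^{21/22}(1/\delta)\big).
\]
\end{corollary}

\begin{proof}
Choose $f,f',f''$ independently and uniformly in $F$. The point $(f'+f'',ff'')$ belongs to $(F+F)\times(F\cdot F)$ and lies on the line $y=f(x-f')$. After the change of variables $(x,y)\mapsto((x-2)/3,y/7)$, condition \eqref{eq:frostman} holds with $t=2s$ and constant $O(K^2)$.
\end{proof}

\section{A remark on the size of the gap}\label{sec:gap}

The gap in Proposition \ref{pro:main} cannot be removed for all parameters. For $\alpha=\beta=1$ we have $\gamma=2$, and Keich \cite{Kei} showed that a logarithmic factor is needed for Besicovitch sets.

We have not tried to optimize the exponent $21/22$, and we do not prove that a logarithmic gap suffices. Better bookkeeping would not give this. The blocks of Section \ref{sec:comb} have length only a small power of $n$. The number of long blocks can therefore be a power of $n$, and each of them carries an error of order at least $\log n$. In view of the estimates of Molter and Rela at the smaller exponents, we expect the following.

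\begin{conjecture}
For $\alpha<\beta<2-\alpha$ there is $\theta$ such that every $E\in F^+_{\alpha\beta}$ has positive measure for the dimension function $r^{(3\alpha+\beta)/2}\log^\theta(1/r)$.
\end{conjecture}

Finally, we point out where the proof uses the real numbers. In Lemma \ref{lem:rigid}, one pair of branching levels excludes more than one consecutive dyadic range from $\Xi-\Xi$. This is the source of the summand $\{0,1\}$. Without it Lemma \ref{lem:sumset} is false, as one sees by taking $S_1$ and $S_2$ to be the even numbers. That example is the branching pattern of the subring $\mathbb{F}_2[[z^2]]$ of $\mathbb{F}_2[[z]]$, where the analogue of \eqref{eq:gamma} fails.

\end{document}
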